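# Analytic quasi-periodic solutions to the nonlinear Klein–Gordon equation on the torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct analytic quasi-periodic solutions to $u_{tt}-\Delta u+u+u^{p+1}=0$ on $\mathbb T^d$, with no smoothing of the nonlinear term. The dimension, the power and the number of frequencies are arbitrary, and the admissible Fourier sites have density one. For even $p$ the mass can be any positive number. For odd nonlinearities with a cubic term, and sites without short linear relations, we give a necessary and sufficient condition for persistence.

**Contents**

1. Introduction and statement of the Theorems
2. The good linear solutions
3. Extraction of parameters
4. The first step
5. The $\theta$ estimates
6. Proof of the Theorems

## 1. Introduction and statement of the Theorems

We study real solutions of
$$u_{tt}-\Delta u+mu+f(u)=0,\qquad x\in\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d.\tag{1.1}$$
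The mass $m>0$ is fixed, and $f(u)=f_0u^{p+1}+O(u^{p+2})$ is real analytic near $0$, with $f_0\ne0$ and $p\ge1$. Fix distinct sites $j_1,\dots,j_b\in\mathbb Z^d$ and put $\lambda_k=\sqrt{|j_k|^2+m}$. The linear equation has the solutions $\sum_k a_k\cos(j_k\cdot x-\lambda_kt)$. We ask whether most small ones survive the nonlinearity.

### 1.1 Statement of the Theorems

**Definition.** The sites *persist* if for every $\varepsilon>0$ there are $C,\delta_0>0$ with the following property. For $0<\delta<\delta_0$ there is a set $\mathcal G\subset(-\delta,\delta)^b$ of measure at least $(1-\varepsilon)(2\delta)^b$ such that, for each $a\in\mathcal G$, (1.1) has a solution
$$u(t,x)=\sum_{k=1}^b a_k\cos\varphi_k+\mathcal R(\varphi),\qquad \varphi_k=j_k\cdot x-\omega_kt.$$
Here $\omega$ is Diophantine, $|\omega-\lambda|\le C\delta^p$, and $\mathcal R$ is a real even function on $\mathbb T^b$ with
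$$\sum_n|\hat{\mathcal R}(n)|e^{|n|}\le C\delta^2,\qquad |n|=\sum_k|n_k|.\tag{1.2}$$

Our arithmetic condition is
$$\lambda_k/\lambda_l\notin\mathbb Q(m)\quad\text{for }k\ne l.\tag{N}$$
For every $m$ it holds on a subset of $(\mathbb Z^d)^b$ of density one. For $m=1$ it says that no product $(|j_k|^2+1)(|j_l|^2+1)$ with $k\neq l$ is a square.

**Theorem 1.** *Let $m=1$ and $f(u)=u^{p+1}$, with arbitrary $p,d,b\ge1$. Sites satisfying (N) persist. Moreover (1.2) holds with $\delta^{p+1}$ in place of $\delta^2$, and $\omega-\lambda=O(\delta^{2p})$ for odd $p$.*

**Theorem 2.** *Let $p$ be even. For every $m>0$, every $f$ as above and all $d,b\ge1$, sites satisfying (N) persist.*

Call $\nu\in\mathbb Z^b$ a *relation* if $\sum\nu_k(\lambda_k,j_k)=0$.

**Theorem 3.** *There is $R_b$, depending only on $b$, with the following property. Let $m>0$, let $f$ be odd with $p=2$, and suppose there is no relation with $0<|\nu|\le R_b$. Then the sites persist if and only if*
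$$\Big(\sum n_k\lambda_k\Big)^2\ne\Big|\sum n_kj_k\Big|^2+m\quad\text{for all }n\in\mathbb Z^b\text{ with }|n|=3.\tag{1.3}$$

Theorem 3 covers $f=\pm u^3$ and the sine-Gordon equation. It shows that every pair of sites persists, for every mass. It also shows that some condition on the sites is needed: $(1,0),(-1,0),(0,1)$ violate (1.3) at $n=(1,1,-1)$.

We do not obtain a necessary and sufficient condition for other powers, or in the presence of short relations. We make no claim about stability.

### 1.2 Some background

The closest result is Wang's theorem [W1]. It takes $m=1$ and replaces $u^{p+1}$ by $\mathcal M*(\mathcal M*u)^{p+1}$, where $\mathcal M$ is a smoothing multiplier depending on $\delta$. It assumes that $p$ is even, that $b>C_pd$, and that the integers $|j_k|^2+1$ are distinct and square-free. It also imposes two geometric conditions. The square-free condition alone implies (N). Theorem 1 removes $\mathcal M$ and the remaining restrictions, and keeps analyticity.

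A Gevrey result without $\mathcal M$, under restrictions of the same kind, was announced in [W2]. The later paper [W3] identifies separation at large scales as the missing ingredient for the polynomial equation, and proves a separation lemma for $d=2$.

The one-dimensional theory goes back to Kuksin [K] and Wayne [Wa]; see also [P]. In higher dimensions, Bourgain [B] used a Fourier multiplier as an external parameter and obtained Gevrey solutions. Berti and Bolle treated forced equations [BB1] and autonomous equations with generic potentials [BB2]. For the Schrödinger equation without parameters, see [W4] and [PP].

### 1.3 The nonlinear matrix equation

Put
$$a=2\delta w,\qquad g=\delta^p,\qquad f_\delta(U)=\delta^{-p-1}f(\delta U),\qquad Jn=\sum n_kj_k,$$
$$B_\omega(n,n')=(n\cdot\omega)(n'\cdot\omega)-Jn\cdot Jn',\qquad Q_\omega(n)=B_\omega(n,n).$$
We omit the subscript when $\omega=\lambda$. For $u=\delta\sum_{n\in\mathbb Z^b}U(n)e^{in\cdot\varphi}$, equation (1.1) becomes
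$$F(U):=g^{-1}(m-Q_\omega)U+f_\delta(U)=0,\tag{1.4}$$
where powers of $U$ are convolution powers. Its linearization is $T(0,0)$ with $V=f_\delta'(U)$, where for $(\theta,j)\in\mathbb R\times\mathbb Z^d$,
$$T(\theta,j)=g^{-1}P+V*,\qquad P(n)=|j+Jn|^2+m-(\theta+n\cdot\omega)^2.$$
Translation by $x\in\mathbb Z^b$ turns $T(\theta,j)$ into $T(\theta+x\cdot\omega,j+Jx)$. Since $P+Q_\omega$ is affine,
$$P(y)-P(y+\mu)-P(y+\nu)+P(y+\mu+\nu)=-2B_\omega(\mu,\nu).\tag{1.5}$$

### 1.4 The multiscale analysis

The framework is Bourgain's [B, Chaps. 19–20], with Cartan estimates as in [BGS]. From it we take the comparison of spans along a chain, eigenvalue variation at large $j$, and the elimination of double resonances. The quadratic Diophantine condition and the large threshold for regular sites come from [BB1]. Imposing the non-resonance conditions on the last iterate follows [BCP]. Independence of square roots, the sub-lattice generated by the sites, and the decomposition of the characteristic into blocks come from [W1, W3]. Reduction modulo a prime was used for the Schrödinger normal form in [PP].

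The main new point is a separation lemma that counts repeated patterns through (1.5). Its constants do not depend on $\delta$, so no intermediate scale is left uncovered. It also bounds the number of singular sites on any path sublinearly in the length of the path, which gives analyticity. The other new ingredients are Lemma 2.2 and the $2$-adic arguments in Lemma 2.6 and Proposition 3.1.

### 1.5 Organization of the paper

Sect. 2 studies the resonances, and sect. 3 proves amplitude-frequency modulation. Sect. 4 constructs a first approximation. Sect. 5 contains the linear analysis, and sect. 6 the Newton scheme.

### Notations

From now on $x,y$ denote lattice points and $t$ denotes a scale. We write $\Lambda_R(x)=\{y:|y-x|\le R\}$ and $\Lambda_R=\Lambda_R(0)$. The restriction to $\Lambda_R$ is $\Pi_R$, and $\mathbf 1_x$ is the unit sequence at $x$. The matrix $T$ restricted to $\alpha\times\alpha$ is $T_\alpha$. A norm without subscript is the $\ell^2$ or operator norm.

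The set $\mathbb L$ is $\{n:|n|\text{ odd}\}$ if $f$ is odd, and $\mathbb Z^b$ otherwise. The space $\mathcal E$ of even sequences supported in $\mathbb L$ is preserved by $F$. Unnumbered constants $c,C$ may change from line to line and never depend on $\delta$.

## 2. The good linear solutions

### 2.1 The definition

The *characteristics* are
$$\mathcal C(\theta,j)=\{n:(\theta+n\cdot\lambda)^2=|j+Jn|^2+m\},\qquad \mathcal C=\mathcal C(0,0)\supset\mathcal S:=\{\pm e_k\}.$$
Two points are *adjacent* if their difference $\nu$ satisfies $|\nu|\le p$ and $|\nu|\equiv p\pmod 2$. This defines connected components. Let
$$U^{(0)}=\sum_k w_k(\mathbf 1_{e_k}+\mathbf 1_{-e_k}),\qquad V^{(0)}=(p+1)f_0(U^{(0)})^p.$$
For even $p$, define polynomials $\Omega_k(w)$ and matrices $\mathcal F_\alpha(w)$ by
$$2\lambda_kw_k\Omega_k=f_0(U^{(0)})^{p+1}(e_k),\qquad \mathcal F_\alpha=\big(V^{(0)}*{}-2(n\cdot\lambda)(n\cdot\Omega)\big)_\alpha.\tag{2.1}$$

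**Definition.** For even $p$, the sites are *good* if the following hold.

- (G1) Every $n\in\mathcal C$ with $|n|$ odd and $|n|\le p+1$ lies in $\mathcal S$.
- (G2) The components of all the sets $\mathcal C(\theta,j)$ have uniformly bounded size.
- (G3) $\det\mathcal F_\alpha\not\equiv0$ for every component $\alpha$ of $\mathcal C$ contained in $\mathbb L\setminus\mathcal S$.

By (G1), a component that meets $\mathcal S$ is contained in $\mathcal S$. Sects. 3–6 prove the following.

**Proposition 2.1.** *The sites persist in each of these two cases.*

- *Case E: $p$ is even and the sites are good.*
- *Case O: $p$ is odd, $m=1$, $f=u^{p+1}$, and (N) holds.*

### 2.2 The arithmetic condition

**Lemma 2.2.** *Assume (N). Then $n\cdot\lambda\ne0$ for $n\ne0$, and $\mathcal C=\mathcal S$. Any $Y\subset\mathbb Z^b$ on which $Q$ agrees with an affine function has at most $2^b$ points. In particular $|\mathcal C(\theta,j)|\le2^b$, and for even $p$ the sites are good.*

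*Proof.* The Galois group of $\mathbb Q(m,\lambda)/\mathbb Q(m)$ acts by $\sigma\lambda_k=\chi_k(\sigma)\lambda_k$. By (N) the characters $\chi_k$ are distinct, hence linearly independent. This gives the first claim.

If $n\in\mathcal C$, then $0\neq(n\cdot\lambda)^2\in\mathbb Q(m)$, so $\sum n_k\lambda_k\chi_k$ is a multiple of a single character. Thus $n=n_ke_k$, and $Q(n)=n_k^2m$ forces $n_k=\pm1$.

The affine function can be chosen with coefficients in $\mathbb Q(m,\lambda)$. Hence $Y$ lies in a variety defined by equations $Q_{\sigma\lambda}(n)=\ell_\sigma(n)$, one for each $\sigma$, with $\ell_\sigma$ affine. We show that this variety has no point at infinity.

Suppose that $0\ne\nu\in\mathbb C^b$ satisfies
$$\Big(\sum_k\nu_k\lambda_k\chi_k(\sigma)\Big)^2=J\nu\cdot J\nu\quad\text{for all }\sigma.$$
The right side is nonzero by independence of the characters, so we may normalize it to $1$. The numbers $r_k=\nu_k\lambda_k$ are then the Fourier coefficients of a function with values $\pm1$ on the group. They are therefore rational, and $\sum r_k^2=1$. Averaging the identity $1=\sum_{k,l} r_kr_l\,j_k\cdot j_l/(\lambda_k\lambda_l)$ over the group gives
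$$1=\sum_k r_k^2|j_k|^2/\lambda_k^2<1,$$
a contradiction. So the variety is finite. It is cut out by quadrics, and Bézout's inequality bounds its size by $2^b$. $\square$

*Remark.* We verify that (N) has density one. For transcendental $m$, it says that the $|j_k|$ are distinct. For algebraic $m$, its failure makes some $(|j_k|^2+m)(|j_l|^2+m)$ a square in $\mathbb Q(m)$. Modulo a degree-one prime of large norm $\ell$, this product is a square for a proportion $\frac12+O(1/\ell)$ of the residues, because $\sum_x\big(\frac{x^2+a}{\ell}\big)=-1$ for $a\not\equiv0$. There are infinitely many such primes, and the Chinese remainder theorem finishes the argument.

**Lemma 2.3.** *Assume $m=1$ and (N). There is $c_0\in(0,1/200]$ such that the following hold for small $g$.*

*(a) $|1-Q(n)|\ge(2+|n|)^{-C}$ for $n\notin\mathcal S$. For $|n|\le g^{-c_0}$, we have $|1-Q(n)|\ge g^{1/100}$ if $n\notin\mathcal S$, and $|n\cdot\lambda|\ge g^{1/100}$ if $n\ne0$.*

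*(b) If $|\omega-\lambda|\le g$, then for every $(\theta,j)$, a ball of radius $g^{-c_0}$ contains at most $2^b$ points with $|P|\le g^{1/3}$.*

*Proof.* A nonzero algebraic integer of degree at most $2^b$, whose conjugates are bounded by $H\ge1$, has modulus at least $H^{-2^b}$. With Lemma 2.2 this proves (a).

For (b), translate the ball to $\Lambda_R$, $R=g^{-c_0}$. Let $Y$ be the set in question, and choose an affine basis $(y_i)$ in $Y$. Each $y\in Y$ satisfies $qy=\sum q_iy_i$ with integers $q_i=O(R^b)$ and $q=\sum q_i\ne0$. Since $P+Q_\omega$ is affine,
$$qQ(y)-\sum q_iQ(y_i)=O(R^{b+2}g^{1/3}).$$
The left side is an algebraic integer with conjugates $O(R^{b+2})$, so it vanishes if $c_0$ is small. Thus $Q$ is affine on $Y$, and Lemma 2.2 applies. $\square$

### 2.3 Counting patterns

A finite set has *length at most* $\ell$, where $\ell\ge1$, if its points can be listed so that $\sum|y_{i+1}-y_i|\le\ell$. A set of $k$ points connected by steps of size at most $L$ has length at most $2Lk$, as one sees by traversing a spanning tree.

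**Lemma 2.4.** *Let $E\ge1$, $q\ge0$, and let $Y\subset\mathbb Z^b$ have length at most $\ell$. Suppose that, for all $L\ge1$ and all linearly independent $\nu_1,\dots,\nu_r\in\Lambda_L$, each translate of their real span contains at most $EL^q$ points $y$ with $y,y+\nu_1,\dots,y+\nu_r\in Y$. Then*
$$|Y|\le(2E)^C\ell^{1-c},$$
*where $C,c>0$ depend only on $b$ and $q$.*

*Proof.* Let $k=|Y|$ and $L_0=\lceil\max(24,E,\ell/k)\rceil$. Put $L_i=L_0^{A^i}$, with an integer $A>3b^2+3q+2$. It suffices to show that $k<L_{4b}$.

Otherwise some block of $L_{4b}$ consecutive points has length at most $2L_0L_{4b}$. For each $i$, divide it into consecutive blocks of $L_i$ points. Let $Z_i(y)$ be the span of the differences within the level $i$ block containing $y$.

The spaces $Z_i(y)$ increase with $i$ and have dimension at most $b$. So there is $i<4b$ such that $Z_i(y)=Z_{i+1}(y)$ for at least three quarters of the points. Also, at least three quarters of the level $i$ blocks have length at most $L=8L_0L_i$. Hence some level $i+1$ block contains $L_{i+1}/2$ points with both properties.

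These points lie in a translate of one space $Z=Z_{i+1}$. Each of them, $y$, admits a basis $\nu_1,\dots,\nu_r\in\Lambda_L$ of $Z$ with all $y+\nu_l\in Y$. There are at most $(3L)^{b^2}$ such bases. Therefore
$$L_{i+1}\le2(3L)^{b^2}EL^q\le L_i^{3b^2+3q+2},$$
contrary to the choice of $A$. $\square$

**Corollary 2.5.** *There is $R(p,b)$ such that (G2) holds whenever there is no relation with $0<|\nu|\le R(p,b)$.*

*Proof.* Let $Y\subset\mathcal C(\theta,j)$ be connected with $k$ points, and suppose there is no nonzero relation in $\Lambda_{pk}$. Let $y$ and $y+\mu$ be two points counted in Lemma 2.4. By (1.5), $B(\mu,\nu_i)=0$ for all $i$, so $Q(\mu)=0$.

By the reverse Cauchy–Schwarz inequality, two points of the hyperboloid $\tau^2-|\xi|^2=m$ with null difference coincide. So $\mu$ is a relation, and $\mu=0$. Lemma 2.4 now gives $k\le2^C(2pk)^{1-c}$, which is false for some $k=k_0(p,b)$. Take $R(p,b)=pk_0$. $\square$

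### 2.4 The cubic blocks

We fix an extension $|\cdot|_2$ of the $2$-adic absolute value to $\mathbb R$.

**Lemma 2.6.** *If $f$ is odd and $p=2$, then (G1) implies (G3).*

*Proof.* Put $\xi_k=w_k^2$, $\Sigma=\sum\xi_k$, $\tau_n=n\cdot\lambda$ and $q_k(n)=\tau_nn_k/\lambda_k$. Then $2\lambda_k\Omega_k=3f_0(2\Sigma-\xi_k)$. The matrix $\mathcal F_\alpha/(3f_0)$ has diagonal entries
$$\sum_kq_k\xi_k+2\Sigma\Big(1-\sum_kq_k\Big).$$
Its other nonzero entries are $2w_kw_l$ at differences $\pm e_k\pm e_l$ with $k\ne l$, and $\xi_k$ at differences $\pm2e_k$.

Suppose first that $n,n-2e_k\in\alpha$. Then $B(n,e_k)=m$, so $Q(n-e_k)=0$ and $\nu=n-e_k$ is a nonzero relation. Translation by $\nu$ preserves $\mathcal C$, so $\alpha=\nu+\mathcal S$ by (G1). With $\tau=\operatorname{diag}(\tau_n)$ we get
$$\mathcal F_\alpha=\mathcal F_{\mathcal S}-2(\nu\cdot\Omega)\tau.$$
The matrix $\mathcal F_{\mathcal S}$ annihilates odd vectors and preserves even ones, while $\tau$ exchanges the two kinds. So $\tau^{-1}\mathcal F_{\mathcal S}$ is nilpotent, and $\det\mathcal F_\alpha$ is a nonzero multiple of $(\nu\cdot\Omega)^{2b}\not\equiv0$.

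Now suppose that no difference $2e_k$ occurs in $\alpha$. Relabel so that $|\lambda_1|_2$ is maximal. Say that $n$ has type I if $\max_k|q_k(n)|_2>|2|_2$, and type II otherwise.

*We claim that $|q_1(n)|_2<|2|_2$ for $n$ of type II.* If not, then $|n_l/\lambda_l|_2\le|n_1/\lambda_1|_2$ for all $l$. An odd number of the $n_l$ are odd, since $n\in\mathbb L$. It follows that $|\lambda_l|_2=|\lambda_1|_2$ whenever $n_l$ is odd, that $n_1$ is odd, and that $|\tau_n|_2=|2\lambda_1|_2$.

Let $\equiv$ denote congruence modulo the maximal ideal. For odd $n_l$,
$$\frac{\lambda_l^2}{\lambda_1^2}\equiv\frac{\lambda_l^2-\tau_n^2}{\lambda_1^2-\tau_n^2}=\frac{|j_l|^2-|Jn|^2}{|j_1|^2-|Jn|^2}\equiv1,$$
because the last fraction is a rational unit. The residue field has characteristic $2$, so $\lambda_l/\lambda_1\equiv1$. Then $\tau_n/\lambda_1\equiv\sum n_l\equiv1$, which contradicts $|\tau_n|_2=|2\lambda_1|_2$. The claim is proved.

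Divide each type I row by its $2$-adically largest $q_k$, divide each type II row by $2$, and reduce the coefficients modulo the maximal ideal. A type I row keeps only its diagonal entry, which is a nonzero polynomial. By the claim, the type II submatrix is the identity at $w=e_1$. So the reduced determinant is a nonzero polynomial. $\square$

## 3. Extraction of parameters

Define a polynomial in $\xi_k=w_k^2$ by
$$h=\frac{f_0}{p+2}(U^{(0)})^{p+2}(0)\quad\text{(Case E)},\qquad h=-\frac12\sum_{|n|\text{ even}}\frac{(U^{(0)})^{p+1}(n)^2}{1-Q(n)}\quad\text{(Case O)}.$$
Put $\Omega_k=(2\lambda_k)^{-1}\partial h/\partial\xi_k$. In Case E this agrees with (2.1).

**Proposition 3.1.** *In both cases $\det(\partial\Omega/\partial w)\not\equiv0$.*

*Proof.* Up to a nonzero factor, $h=\sum_{|\mu|=r}\binom r\mu^2c_\mu\xi^\mu$, with multinomial coefficients $\binom r\mu$. In Case E, $r=p/2+1$ and $c_\mu=1$. In Case O, $r=p+1$ is even and
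$$c_\mu=\mathbb E\,\frac1{1-Q(n)},\qquad n=\sum_{i\in S}v_i.$$
Here the list $v_1,\dots,v_{2r}$ contains each of $e_k$ and $-e_k$ exactly $\mu_k$ times, and $S$ is a uniformly random set of $r$ indices.

At $\xi=e_1$, and for distinct $k,l\ge2$, the Hessian entries are
$$h_{11}=r(r-1),\quad h_{1k}=r^2(r-1),\quad h_{kk}=\tfrac12r^2(r-1)^2,\quad h_{kl}=r^2(r-1)^2,\tag{3.1}$$
each multiplied by one of the $c_\mu$. In Case E, the Schur complement of $h_{11}$ is $-r^2(r-1)(\mathbf E+\frac{r-1}2I)$, where $\mathbf E$ is the matrix of ones. It is negative definite.

In Case O we show that $|c_\mu|_2=1$. Since $r$ is even, every row of the Hessian then has its strictly largest $2$-adic entry on the diagonal, and the determinant is nonzero.

We have
$$Q(n)=r+2\sum_{i<i',\ i,i'\in S}B(v_i,v_{i'}).$$
So $Q(n)/2$ is a quadratic polynomial in the indicators of the events $i\in S$, with algebraic integer coefficients. In particular $c_\mu=\sum_{s\ge0}\mathbb E\,Q(n)^s$ converges $2$-adically. A product of $k$ distinct indicators has mean $\pi_k=(r)_k/(2r)_k$, in falling factorials. This vanishes for $k>r$, and for $k\le r$,
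$$\pi_k=\frac{(r-\lceil k/2\rceil)_{\lfloor k/2\rfloor}}{2^{\lceil k/2\rceil}\cdot(\text{odd integer})}.$$

For $s\ge2$ and $k\le2s$, it follows that $|2^s\pi_k|_2<1$. This is clear for $k\le2s-2$. For $k=2s-1,2s$, the numerator contains $r-2$ if $s=2$, and two consecutive integers if $s\ge3$. Hence $|\mathbb E\,Q^s|_2<1$ for $s\ge2$.

Finally, $\sum v_i=0$ gives $\sum_{i<i'}B(v_i,v_{i'})=-r$. So $\mathbb E\,Q=r-2r\pi_2=r^2/(2r-1)$, and $|\mathbb E\,Q|_2<1$ as well. $\square$

Outside a set of arbitrarily small measure, $(-\frac12,\frac12)^b$ is therefore a finite union of cubes $\mathcal W$ of the following kind. If $\rho_0$ is the side of $\mathcal W$ and $\mathcal O$ is its complex $3\rho_0$-neighborhood, then on $\mathcal O$ each $w_k$ is close to a nonzero constant, and $\partial\Omega/\partial w$ is close to an invertible constant matrix.

We fix one such cube. It suffices to solve (1.4) for $w$ outside a subset of $\mathcal W$ of arbitrarily small relative measure.

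## 4. The first step

Put $\kappa=1$ in Case E and $\kappa=g$ in Case O. In Case E also put $c_0=1$. For a number $\beta\in[\frac34,1)$ to be fixed in sect. 5.1, let
$$\phi_s(\ell)=\ell+s\ell^\beta,\qquad\|U\|_s=\sum_ne^{\phi_s(|n|)}|U(n)|.$$
These are algebra norms, because $\phi_s$ is increasing and subadditive.

### 4.1 The first approximate solution

**Lemma 4.1.** *For small $\delta$ there are $\omega(w)$ and $U_0(w)\in\mathcal E$, holomorphic on $\mathcal O$ and real for real $w$, with*
$$\omega=\lambda+g\kappa(\Omega+o(1)),\qquad\|U_0-U^{(0)}\|_3\le Cg.$$
*Let $E_0=\sup_{\mathcal O}\|F(U_0)\|_2$. In Case E, $\operatorname{supp}U_0\subset\Lambda_{p+1}$ and $E_0=O(\delta)$, with $E_0=O(g)$ for a pure power. In Case O, $\operatorname{supp}U_0\subset\Lambda_{g^{-c_0}}$ and $E_0\le\exp(-g^{-c_0/2})$.*

*Proof.* Let $U^{(1)}$ equal $-f_0(m-Q)^{-1}(U^{(0)})^{p+1}$ off $\mathcal S$, and $0$ on $\mathcal S$. It is well defined by (G1) or Lemma 2.2. In Case E take $\omega=\lambda+g\Omega$ and $U_0=U^{(0)}+gU^{(1)}$.

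In Case O introduce a complex coupling $\zeta$, $|\zeta|\le g^{1/5}$. We seek $\tilde\omega$ and $\tilde U=U^{(0)}+W$, with $W$ even and supported in $\Lambda_{g^{-c_0}}\setminus\mathcal S$, such that
$$\tilde\omega_k=\big(\lambda_k^2+\zeta\tilde U^{p+1}(e_k)/w_k\big)^{1/2},\qquad W=-\zeta(1-Q_{\tilde\omega})^{-1}\tilde U^{p+1}\ \text{ on that set}.$$
On the ball $|\tilde\omega-\lambda|+\|W\|_3\le g^{1/10}$, Lemma 2.3(a) gives $|1-Q_{\tilde\omega}|\ge\frac12g^{1/100}$. The right sides map this ball into itself, with Lipschitz constant $O(g^{1/5-3/100})$. So there is a unique fixed point, holomorphic in $(w,\zeta)$.

By parity $(U^{(0)})^{p+1}(e_k)=0$. Differentiating the definition of $h$ gives
$$(p+1)\big((U^{(0)})^pU^{(1)}\big)(e_k)=w_k\,\partial h/\partial\xi_k.$$
Cauchy's estimates in $\zeta$ therefore give, for $|\zeta|\le24g$,
$$\tilde\omega=\lambda+\zeta^2\Omega+O(g^{12/5}),\qquad\tilde U=U^{(0)}+\zeta U^{(1)}+O(g^{8/5}).\tag{4.1}$$
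Define $\omega$ and $U_0$ by setting $\zeta=g$. Then $F(U_0)=(1-\Pi_{g^{-c_0}})U_0^{p+1}$, so $E_0\le C\exp(-g^{-c_0\beta})$. $\square$

In Case O, uniqueness also gives the scaling law
$$\tilde U(\varsigma w,g)=\varsigma\tilde U(w,\varsigma^pg),\qquad\tilde\omega(\varsigma w,g)=\tilde\omega(w,\varsigma^pg)\qquad(w,\varsigma w\in\mathcal W).\tag{4.2}$$
By the choice of $\mathcal W$, we may assume $\varsigma^p\in[\frac12,2]$ here.

The map $\omega(w)$ will not be changed again. The map $(\omega-\lambda)/(g\kappa)$ is bi-Lipschitz on $\mathcal W$, uniformly in $\delta$. Moreover each $\nu\ne0$ has a coordinate direction $k=k(\nu)$ such that
$$|\partial_{w_k}(\nu\cdot\omega)|\ge cg\kappa|\nu|\quad\text{within distance }2\rho_0\text{ of }\mathcal W.\tag{4.3}$$

### 4.2 Inverting the blocks

**Lemma 4.2.** *Let $1\le s\le2$ and $\|V-f_\delta'(U_0)\|_s=o(\kappa)$ as $\delta\to0$.*

*(a) Fix a component $\alpha$ of $\mathcal C(\theta_0,j)$, a point $x\in\alpha$ and $A\ge1$. Let $T=T(\theta,j)$ with $\theta=\theta_0+O(g)$, and suppose $\|T_\alpha^{-1}\|\le A$. Then there is $v$, supported within distance $p$ of $\alpha$, with $\sum|v|\le2|\alpha|A$ and $\|Tv-\mathbf 1_x\|_s=o(1)$.*

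*(b) For each $k$ there is $v\in\mathcal E$, supported in the ball of Lemma 4.1, with $\|v\|_s\le C/\kappa$ and $\|T(0,0)v-\mathbf 1_{e_k}-\mathbf 1_{-e_k}\|_s=o(1)$.*

*Proof.* (a) Let $v^0=T_\alpha^{-1}\mathbf 1_x$. At the finitely many $y\notin\alpha$ adjacent to $\alpha$, $P(y)$ stays away from $0$. Put $v^1(y)=-g(V*v^0)(y)/P(y)$ at these points, and $v=v^0+v^1$. At points that are neither in $\alpha$ nor adjacent to it, $V^{(0)}*v^0$ vanishes. So the error is $O(g+\|V-V^{(0)}\|_s)$.

(b) By Cauchy's estimate, $\partial_{w_l}[F(U_0)]=O(E_0)=o(\kappa)$. Computing this derivative gives
$$T(0,0)\,\partial_{w_l}U_0=2\kappa\sum_k\lambda_kw_k\,\partial_{w_l}\Omega_k\,(\mathbf 1_{e_k}+\mathbf 1_{-e_k})+o(\kappa).$$
The matrix $(\lambda_kw_k\partial_{w_l}\Omega_k)$ is invertible, so a linear combination of the $\partial_{w_l}U_0$ works. $\square$

## 5. The $\theta$ estimates

In this section $V(w)$, $w\in\mathcal W$, is any Borel family of real even sequences with the following properties, for a constant $C_V\ge3$.

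- (V1) $\|V\|_1\le C_V$, and $\|V-f_\delta'(U_0)\|_1\to0$ uniformly as $\delta\to0$. In Case O the latter norm is at most $\exp(-g^{-c_0/4})$.
- (V2) For each $A\ge C_V$, $\mathcal W$ can be partitioned into cubes $I$ of side $\rho\ge\exp(-(\log A)^{C_V})$. Each cube carries an even $V_I$, holomorphic on the $\rho$-neighborhood of $I$ and real for real $w$. There $\|V_I\|_1,\|\partial_wV_I\|_1\le C_V$, and on $I$ we have $\|V-V_I\|_1\le e^{-A}$.

The exponents $c_1,C_0,\dots,C_3$ below depend neither on $C_V$ nor on the Diophantine constant $\gamma$. The meaning of "large" may depend on both. The rate of convergence in (V1) affects only how small $\delta$ must be.

A site $y$ is *singular* if $|P(y)|\le4C_Vg$, and *regular* otherwise.

### 5.1 Diophantine $\omega$ and separation

For small $\gamma>0$ we impose
$$|\nu\cdot\omega|\ge\gamma g\kappa|\nu|^{-b},\qquad\big|\det\big(B_\omega(\nu_i,\nu_l)\big)\big|\ge\gamma g\kappa\big(\max|\nu_i|\big)^{-b^2-1}.\tag{5.1}$$
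The first condition is for all $\nu\ne0$. The second is for all $\nu_1,\dots,\nu_r$ such that the $J\nu_i$ are linearly independent.

This excludes a set of $w$ of measure $O(\gamma)$. For the first condition, use (4.3). For the second, let $G$ be the Gram matrix of the $J\nu_i$. The determinant equals $\pm(\det G-q(\omega))$, where $q$ is a nonnegative quadratic form and $\det G\ge1$. Where the determinant is at most $\frac12$ in modulus, $\omega\cdot\nabla q=2q\ge1$. Integrating along rays in $\omega$, we see that it is smaller than $\eta$ on a set of $w$ of measure $O(\eta/(g\kappa))$. It remains to sum over the $\nu_i$.

A set $X$ is *$M$-sparse* if every subset of length at most $\ell$ has at most $M\ell^{1-c_1}$ points.

**Lemma 5.1.** *There are $c_1\in(0,\frac12]$ and $C_0\ge1$ such that, under (5.1) and for small $\delta$,*
$$|\nu\cdot\omega|\ge\gamma g|\nu|^{-C_0}\qquad(\nu\ne0),\tag{5.2}$$
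*and every set of singular sites on which $J$ is injective is $C$-sparse. The constant $C$ is independent of $\theta$, $j$ and $\delta$.*

*Proof.* In Case E, (5.2) is part of (5.1). In Case O, use Lemma 2.3(a) when $|\nu|\le g^{-c_0}$, and $\kappa\ge|\nu|^{-1/c_0}$ otherwise.

Let $Y$ be such a set of singular sites, of length at most $\ell$. If $y$ and $y+\mu$ are two points counted in Lemma 2.4, then (1.5) gives $|B_\omega(\mu,\nu_i)|\le8C_Vg$. We claim that
$$|J\mu|\le C\kappa^{-1}L^{q},\qquad q=q(b).$$
If the $J\nu_i$ are independent, this follows from Cramer's rule and (5.1).

Otherwise there is an integer combination $\nu\ne0$ of the $\nu_i$, with coefficients $O(L^b)$, such that $J\nu=0$. Then $|\mu\cdot\omega|\,|\nu\cdot\omega|=|B_\omega(\mu,\nu)|\le CL^bg$. By (5.1), this gives a bound of the claimed form for $|\mu\cdot\omega|$, and hence for all $|J\mu\cdot J\nu_i|$. The vector $J\mu$ lies in the span of the $J\nu_i$. A basis chosen among them has Gram determinant at least $1$, so Cramer's rule proves the claim.

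Since $J$ is injective on $Y$, Lemma 2.4 gives $|Y|\le C\kappa^{-C'}\ell^{1-c'}$, where $C',c'$ depend only on $b,d$. This suffices if $\kappa^{-C'}\le\ell^{c'/2}$.

Otherwise we are in Case O, and $g<\ell^{-c'/2C'}$. Cut the listing of $Y$ into at most $1+\ell g^{c_0}$ pieces, each inside a ball of radius $g^{-c_0}$. Lemma 2.3(b) gives $|Y|\le2^b(1+\ell g^{c_0})$, which is again of the required form. $\square$

We now fix $\beta=1-c_1/2$.

### 5.2 Good sites

A site $x$ is *$(s,R)$-good* for $T=T(\theta,j)$ if every finitely supported $\psi$ satisfies
$$|\psi(x)|\le e^R\max_{\Lambda_R(x)}|T\psi|+\tfrac14\sup_ye^{-\phi_s(|x-y|)}|\psi(y)|.\tag{5.3}$$
The property survives decreasing $s$ or increasing $R$. Regular sites are $(1,0)$-good.

The right side of (5.3) is a sum of two seminorms, and $T$ is symmetric. By Hahn–Banach, (5.3) is therefore equivalent to the existence of a real $v$, supported in $\Lambda_R(x)$, with
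$$\sum|v|\le e^R,\qquad\sum_ye^{\phi_s(|x-y|)}\,|(Tv-\mathbf 1_x)(y)|\le\tfrac14.\tag{5.4}$$

Let $\sigma(T,\Lambda)$ be the least singular value of $T:\ell^2(\Lambda)\to\ell^2(\mathbb Z^b)$. If every site of $\Lambda$ is $(0,R)$-good, then (5.3) at a maximum of $|\psi|$ gives
$$\sigma(T,\Lambda)\ge\tfrac12e^{-R}|\Lambda|^{-1/2}.\tag{5.5}$$

**Lemma 5.2.** *There is $C_1$ such that the following holds for large $M$. Let $R=M^{C_1}$, $\Lambda=\Lambda_R(x)$ and $1/M\le s\le1$. Suppose that $X\subset\Lambda$ is $M$-sparse, that the sites of $\Lambda\setminus X$ are $(s,M)$-good, and that $\sigma(T,\Lambda)\ge e^{-M}$. Then $x$ is $(s-1/M,2R)$-good.*

*Proof.* We use a maximum principle. Let $\varrho$ be a pseudometric, and suppose that $|\psi(y)|\le A+\frac14\sup_ze^{-\phi_s(\varrho(y,z))}|\psi(z)|$ for all $y$ in a set $G$. Then for every $y$,
$$|\psi(y)|\le2A+\sup_{z\notin G}e^{-\phi_s(\varrho(y,z))}|\psi(z)|.\tag{5.6}$$
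Indeed, if the supremum $S$ over all $z$ is attained in $G$, subadditivity gives $S\le A+S/4$.

*Clusters.* Put $L=M^4$, and split $X$ into clusters by joining points at distance at most $L$. A cluster $Y$ has length at most $2L|Y|$, so sparseness gives $|Y|\le(2ML)^{1/c_1}$. Its $L/2$-neighborhood $Y^*$ has diameter at most $L|Y|$, which is at most $R/4$ if $C_1$ is large. Let $\varrho$ be the path pseudometric obtained from $|y-z|$ by making travel inside each $Y^*$ free.

*Crossing one cluster.* Put $E=\max_{\Lambda_{2R}(x)}|T\psi|$ and $X^+=X\cup\Lambda^c$. By (5.6), for every $z$,
$$|\psi(z)|\le2e^ME+\sup_{v\in X^+}e^{-\phi_s(|z-v|)}|\psi(v)|.$$
Let $y_0\in Y\cap\Lambda_{R/2}(x)$, and let $\chi$ be the indicator of $Y^*\subset\Lambda$. Then
$$|\psi(y_0)|\le e^M\|T(\chi\psi)\|\le e^M\Big(|\Lambda|E+\sum_{\chi(y)\ne\chi(z)}|V(y-z)|\,|\psi(z)|\Big).$$
For a pair $y,z$ in this sum and $v\in X^+$,
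$$|y-z|+|z-v|\ge\max(|y-v|,|z-v|)\ge\max\big(L/2,\varrho(y_0,v)\big).$$
Also, the sum of $|V(y-z)|e^{\phi_s(|y-z|)}$ over these pairs is at most $2|\Lambda|C_V$. Lowering $s$ to $s'=s-1/(2M)$ gains a factor $\exp(-(L/2)^\beta/2M)\le e^{-M^2/4}$. Therefore
$$|\psi(y_0)|\le e^{3M}E+\tfrac14\sup_ve^{-\phi_{s'}(\varrho(y_0,v))}|\psi(v)|.$$
By hypothesis the same inequality holds on $\Lambda_{R/2}(x)\setminus X$. So (5.6) gives
$$|\psi(x)|\le2e^{3M}E+\sup_{|z-x|>R/2}e^{-\phi_{s'}(\varrho(x,z))}|\psi(z)|.\tag{5.7}$$

*The distance lost.* Let $\ell=|x-z|>R/2$. A minimizing path can be chosen to use each $Y^*$ at most once. If the clusters used contain $k$ points in total, then $\ell\le\varrho(x,z)+Lk$. Their union has length at most $\ell+4Lk$, so $k\le M(\ell+4Lk)^{1-c_1}$. Hence
$$k\le\max\big(2M\ell^{1-c_1},(8ML)^{1/c_1}\big).$$
For large $C_1$ this gives $Lk\le\ell^\beta/8M$. Consequently
$$\phi_{s'}(\varrho(x,z))\ge\phi_{s'}(\ell)-2Lk\ge\phi_{s-1/M}(\ell)+\log4.$$
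Inserting this in (5.7) proves the lemma. $\square$

### 5.3 Large spatial frequencies

**Lemma 5.3.** *Let $C_2=C_0C_1+1$. Let $t$ be large, $R'=(2t)^{C_1}$ and $|j|\ge t^{C_2}$. There are $2|\Lambda_{R'}|$ real roots $\theta_i(j)$, depending on $(\omega,V)$, with the following properties.*

*(a) A change $(\Delta\omega,\Delta V)$ moves each root by at most $CR'|\Delta\omega|+2g\|\Delta V\|_1/|j|$.*

*(b) Under (5.1), if $|\theta-\theta_i(j)|\ge ge^{-2t}$ for all $i$, then $0$ is $(\frac12,2R')$-good for $T(\theta,j)$.*

*Proof.* The origin is regular unless $|j|/2\le|\theta|\le2|j|$. We treat positive $\theta$; negative $\theta$ is symmetric.

On this interval $\partial_\theta T_{\Lambda_{R'}}\le-|j|/2g$. The matrix is positive definite at the left endpoint and negative definite at the right one. So each ordered eigenvalue has exactly one zero $\theta_i(j)$, and the min-max principle gives (a). Under the hypothesis of (b), it also gives $\sigma(T,\Lambda_{R'})\ge e^{-2t}$.

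Two singular sites $y,y'\in\Lambda_{R'}$ with $Jy=Jy'$ satisfy $|(y-y')\cdot\omega|\le Cg/|j|$. By (5.2) they coincide. Thus the singular sites form a $C$-sparse set by Lemma 5.1, and Lemma 5.2 applies with $M=2t$ and $s=1$. $\square$

### 5.4 A Cartan estimate

We use Cartan's classical estimate [L, Lecture 11] in this form. Let $G$ be holomorphic on $|z|\le12$, with $|G|\le2$ and $|G(z_0)|\ge e^{-H}$ for some $z_0\in[-1,1]$ and $H\ge1$. Then for $0<\mu<\frac12$, we have $|G|\ge\mu^{CH}$ on $[-1,1]$ outside a set of measure $\mu$.

**Lemma 5.4.** *Let $t,K\ge1$ and $e^{-t}\le\eta\le1$. Let $A(z):\mathbb C^n\to\ell^2$ be holomorphic on $|z|\le12$, with $\|A(z)-A(0)\|\le\eta/4n$. Suppose that $A(0)$ has at most $K$ singular values below $\eta$, and that the least singular value satisfies $\sigma(A(z_0))\ge e^{-t}$ for some $z_0\in[-1,1]$. Then $\sigma(A(z))\ge e^{-CKt^2}$ on $[-1,1]$ outside a set of measure $e^{-2t}$.*

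*Proof.* Define $S=\max(|A(0)|,\eta)$ by functional calculus, and put $\tilde A=AS^{-1}$. All singular values of $\tilde A(z)$ are at most $1+1/4n$, and all but $K$ are at least $1-1/4n$. Moreover
$$\|S\psi\|\le\|A(z_0)\psi\|+2\eta\|\psi\|\le3e^t\|A(z_0)\psi\|.$$
So $G(z)=\det(\tilde A(z_0)^*\tilde A(z))$ satisfies $|G|\le2$ and $G(z_0)\ge\frac12(3e^t)^{-2K}$. Since $|G(z)|\le2\sigma(A(z))/\eta$, the scalar estimate concludes the proof. $\square$

### 5.5 The iterative $\theta$ estimates

Call an integer $t\ge3$ *short* if we are in Case O and $t^{4C_1}\le g^{-c_0}$. Put
$$K=\begin{cases}t,&t\text{ short},\\(t/\kappa)^{b+d+1},&\text{otherwise},\end{cases}\qquad M=Kt^3,\qquad R=M^{C_1}.$$
If $t$ is not short, then $1/\kappa\le t^{4C_1/c_0}$. So there is an integer $C_3$ with $(3R)^b\le t^{C_3-1}$ in all cases.

We say *$t$-good* for $(1/t,t^{C_3})$-good, and *$t$-bad* for its negation. We also put
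$$t_0=\lceil\log^2t\rceil,\qquad t_1=7t_0^{C_3},\qquad\eta=\exp(-2t_0^{C_3}).$$

**Proposition 5.5.** *Given $\varepsilon>0$ there is $t_*$ such that, for small $\delta$, the following holds for $w$ in a set $\mathcal W'\subset\mathcal W$ of relative measure at least $1-\varepsilon$. For every integer $t\ge\log^2t_*$ and every $j$, the set of $\theta$ for which $0$ is $t$-bad for $T(\theta,j)$ is covered by $t^{C_3}$ intervals of total length at most $ge^{-t}$.*

*Proof.* Choose $\gamma$ small, impose (5.1), and take $t_*$ large. Lemma 5.3 settles the case $|j|\ge t^{C_2}$, so let $|j|<t^{C_2}$. The origin is regular unless
$$\theta=\theta_0+g\theta',\qquad\theta_0=\pm\sqrt{|j|^2+m},\qquad|\theta'|\le4C_V/\sqrt m.\tag{5.8}$$

*Step 1: the initial scales $t\le t_*$.* Only finitely many $j$ occur. Let $\alpha$ be the component of $0$ in $\mathcal C(\theta_0,j)$. By (G2) or Lemma 2.2, $|\alpha|\le K_0$ with $K_0$ independent of $j$. Put $\tau=\operatorname{diag}(\theta_0+n\cdot\lambda)$, so that $\|\tau^{-1}\|\le m^{-1/2}$. Then
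$$T_\alpha=-2\tau(\theta'+Z)+O(g),$$
where the matrix $Z$ is independent of $\theta'$ and $\|Z\|\le C$.

Remove the $\theta'$ within $e^{-2t}$ of an eigenvalue of $Z$. For the others, Cramer's rule gives $\|T_\alpha^{-1}\|\le Ce^{2K_0t}$ when $\delta$ is small. By Lemma 4.2(a) and (5.4), the origin is $t$-good.

*Step 2: double resonances.* Let $t>t_*$ be not short, and put $L=t/\kappa$. For the roots of Lemma 5.3 at scale $t_0$, we require
$$|\nu\cdot\omega+\theta_i(j')-\theta_{i'}(j'')|\ge2ge^{-2t_0}\tag{5.9}$$
whenever $L<|\nu|\le2R$ and $L<|j'|,|j''|\le t^{C_2}+CR$.

To estimate the measure, use (V2) with $A=2t_0$. Replacing $V$ by $V_I$ moves the roots by less than $ge^{-2t_0}$. By (4.3) and Lemma 5.3(a), the expression in (5.9) is then monotone in the direction $k(\nu)$, with slope at least
$$cg\kappa L-Cg(2t_0)^{C_1}\ge g.$$
So each condition fails on a set of relative measure at most $Ce^{-2t_0}/\rho\le e^{-t_0}$. There are at most $t^C$ conditions, and $\sum_{t>t_*}t^Ce^{-t_0}$ is small. Conditions (5.1) and (5.9) define $\mathcal W'$.

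*Step 3: two consequences of the smaller scales.* Let $w\in\mathcal W'$ and $t>t_*$, and assume the proposition at the scales $t_0,t_1<t$. We claim:

- (A) For every $\theta$, the operator $T(\theta,j)$ on $\ell^2(\Lambda_R)$ has at most $K$ singular values below $2\eta$. If $\sigma(T(\theta,j),\Lambda_R)\ge e^{-M}$, then $0$ is $t$-good.
- (B) Every interval of length $g\eta^3$ contains a $\theta$ with $\sigma(T(\theta,j),\Lambda_R)\ge2\exp(-t^{1/4})$.

Let $X$ be the set of $t_0$-bad sites in $\Lambda_R$. We first show that $|X|\le K$. For short $t$, this is Lemma 2.3(b).

Suppose $t$ is not short. By Lemma 5.3 and (5.9), the sites $y\in X$ with $|j+Jy|>L$ are within distance $L$ of each other. Now fix $j'$ with $|j'|\le L$. For the sites $y\in X$ with $j+Jy=j'$, the numbers $\theta+y\cdot\omega$ lie in $t_0^{C_3}$ intervals of length at most $ge^{-t_0}$. By (5.2), each interval contains at most one of them. Thus
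$$|X|\le(3L)^b+(3L)^dt_0^{C_3}\le K.$$

Now (5.5) on $\Lambda_R\setminus X$ and the min-max principle give the first part of (A). Since $|X|\le M$, the set $X$ is $M$-sparse, and Lemma 5.2 with $s=1/t_0$ gives the second part.

For (B), note that $|\Lambda_R|ge^{-t_1}<g\eta^3$. So the interval contains a $\theta$ for which all sites of $\Lambda_R$ are $t_1$-good. Then apply (5.5).

*Step 4: the scale $t$.* Cover the two intervals (5.8) by $O(\eta^{-2})$ intervals of the form $\theta=\bar\theta+g\eta^2z$, $z\in[-1,1]$. For complex $|z|\le12$, the operator on $\ell^2(\Lambda_R)$ varies by at most $t^C\eta^2\le\eta/(4|\Lambda_R|)$.

By (A), (B) and Lemma 5.4, the set of $\theta$ in (5.8) with $\sigma(T(\theta,j),\Lambda_R)<e^{-M}$ has measure at most $Cge^{-2t}\le ge^{-t}$. Its boundary points inside (5.8) are zeros of $\det\big((T^2)_{\Lambda_R}-e^{-2M}\big)$, a polynomial in $\theta$ of degree $4|\Lambda_R|$. So the set consists of at most $t^{C_3}$ intervals. Outside it the origin is $t$-good, by (A). $\square$

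## 6. Proof of the Theorems

### 6.1 Return to $\theta=0$

We still assume (V1) and (V2).

**Proposition 6.1.** *Given $\varepsilon>0$ there is $N_0$ such that the following holds for small $\delta$, outside a set of $w$ of relative measure $2\varepsilon$. Condition (5.1) is satisfied, and every $x$ with $|x|>N_0$ is $t$-good for $T(0,0)$, where $t=\lceil\log^2|x|\rceil$.*

*Proof.* Fix $x$ and put $j=Jx$. It suffices to show that $x$ is $t$-bad on a subset of $\mathcal W'$ of relative measure at most $e^{-t}$, since this is summable in $x$. There are four ranges.

*(i) Case O with $|x|\le g^{-c_0}$.* The site $x$ is regular, by Lemma 2.3(a).

*(ii) Case O with $|x|>g^{-c_0}$ and $|x|(1+|j|)\le g^{-3/2}$.* Here $t$ is comparable to $\log^2g$, so it is short. We may assume $|x\cdot\lambda|\le C(1+|j|)$, since otherwise $x$ is regular. Fix $w$ and consider, with $\zeta=2gz$,
$$A(z)=\big(1-Q_{\tilde\omega(w,\zeta)}+(p+1)\zeta\,\tilde U(w,\zeta)^p*\big)_{\Lambda_R(x)}.$$
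By (4.1), $\|A(z)-A(0)\|\le CRg^{1/2}$ for $|z|\le12$. By Lemma 2.3, the diagonal matrix $A(0)$ has at most $2^b$ diagonal entries of modulus below $g^{1/3}$, and none below $e^{-t}$.

Lemma 5.4 applies with threshold $g^{1/3}$ and $z_0=0$. It gives $\sigma(A(z))\ge e^{-Ct^2}$ outside a set of measure $e^{-2t}$. By (4.2), varying $z$ amounts to moving $w$ along a ray. Integrating over rays and using (V1), we obtain $\sigma(T(0,0),\Lambda_R(x))\ge e^{-M}$ outside a set of measure $Ce^{-2t}$. The ball contains at most $2^b$ singular sites, so Lemma 5.2 shows that $x$ is $t$-good.

In all remaining situations,
$$\kappa|x|(1+|j|)\ge|x|^{1/3}.\tag{6.1}$$

*(iii) $|j|\ge t^{C_2}$.* By Lemma 5.3, it suffices that $|x\cdot\omega-\theta_i(j)|\ge ge^{-2t}$ for all $i$. Use (V2) with $A=2t$, as in Step 2. In the direction $k(x)$ the slope is at least
$$cg\kappa|x|-Cg\kappa R'-Cg/|j|\ge g/|j|,$$
by (6.1). The excluded set has relative measure at most $C|\Lambda_{R'}||x|e^{-2t}/\rho\le e^{-t}$.

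*(iv) $|j|<t^{C_2}$.* Now $\kappa|x|\ge|x|^{1/4}$. Use (V2) with $A=M$; its cubes have side $\rho\ge12|x|^{-1/4}$. Let $\bar w\in I\cap\mathcal W'$ be a point where $x$ is $t$-bad, hence singular. Put
$$w(z)=\bar w+\frac{\eta^2z}{\kappa|x|}e_{k(x)},\qquad\theta(z)=x\cdot\omega(w(z)).$$
Let $A(z)$ be the operator $T(\theta(z),j)$ on $\ell^2(\Lambda_R)$, formed with $\omega(w(z))$ and $V_I(w(z))$. For $|z|\le12$, it differs from the same operator formed with $\omega(\bar w)$ and $V(\bar w)$ by at most
$$t^C|x|^{-1/4}+e^{-M}\le\exp(-t^{1/4}).$$
Moreover $|\theta(z)-\theta(0)|\le Cg\eta^2$, while $\theta([-1,1])$ has length at least $cg\eta^2$ by (4.3).

So (A) and (B) at $\bar w$ supply the hypotheses of Lemma 5.4. We get $\sigma(A(z))\ge2e^{-M}$ outside a set of measure $e^{-2t}$. For such $z$, if $w(z)\in I\cap\mathcal W'$, then (A) at $w(z)$ shows that $x$ is $t$-good.

On each line in the direction $k(x)$, cover the bad points by such segments with bounded overlap. By Fubini's theorem, the bad set has relative measure at most $Ce^{-2t}$. $\square$

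### 6.2 The Newton scheme

Let $N_1$ be a large constant in Case E, and $N_1=g^{-c_0}$ in Case O. Put
$$N_r=2^{r-1}N_1,\qquad A_r=\exp\big((\log N_r)^{2C_3+1}\big),\qquad s_r=1+\frac1{r+1}.$$
By repeated bisection, form nested partitions of $\mathcal W$ into cubes of side $\rho_r\in[\frac12A_r^{-2},A_r^{-2}]$, $r\ge1$. Declare $\mathcal W$ *admissible* of generation $0$.

A cube of generation $r\ge1$ is *admissible* if its parent is admissible and the following holds. There are a point $w^*$ in the cube and a real linear map $H:\Pi_{N_r}\mathcal E\to\Pi_{2N_r}\mathcal E$ such that, in the operator norm of $\|\cdot\|_{s_{r-1}}$,
$$\|H\|\le A_r,\qquad\|T(w^*)H-1\|\le\tfrac12,\qquad\text{where }T=F'(U_{r-1}).\tag{6.2}$$
On the complex $2\rho_r$-neighborhood of such a cube, define
$$U_r=U_{r-1}-H(\Pi_{N_r}TH)^{-1}\Pi_{N_r}F(U_{r-1}).$$

Let $E_r$ be the supremum of $\|F(U_r)\|_{s_r}$ over these neighborhoods. We show by induction that $E_r\le\exp(-N_{r+1}^{1/3})$, and that $U_r-U_0$ and its $w$-derivative have $s_r$-norm at most $1$, the derivative on the $\rho_r$-neighborhood. This holds for $r=0$ when $\delta$ is small.

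On the $2\rho_r$-neighborhood, $\|(T(w)-T(w^*))H\|\le CN_r^2\rho_rA_r\le\frac14$. So $U_r$ is well defined and holomorphic, and $\Delta=U_r-U_{r-1}$ satisfies
$$\|\Delta\|_{s_{r-1}}\le4A_rE_{r-1},\qquad\|T\Delta\|_{s_{r-1}}\le7E_{r-1}.$$
Since $F(U_r)=(1-\Pi_{N_r})(F(U_{r-1})+T\Delta)+O(\Delta^2)$,
$$E_r\le\Big(8e^{-N_r^\beta/(r(r+1))}+CA_r^2E_{r-1}\Big)E_{r-1}\le e^{-N_r^{1/3}/2}E_{r-1}.$$
By Cauchy's estimate, $\|\partial_w\Delta\|_{s_{r-1}}\le CA_r^3E_{r-1}$ on the $\rho_r$-neighborhood. These bounds have sum at most $1$ for large $N_1$, which closes the induction.

For $w\in\mathcal W$, let $U(w)$ be the last iterate defined at $w$, or the limit if all iterates are defined. Then, whenever $U_r(w)$ is defined,
$$\|U-U_r\|_1\le8A_{r+1}E_r.\tag{6.3}$$

The family $V=f_\delta'(U)$ satisfies (V1). It also satisfies (V2). Indeed, given $A$, take the least $r\ge0$ with $N_{r+1}\ge A^5$. On each cube of generation $r$, use the last iterate of index at most $r$. If $r\ge1$ then $N_r<A^5$, which gives the lower bound on $\rho_r$. The resulting constant $C_V$ is independent of $N_1$ and $\delta$.

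### 6.3 Proof of Proposition 2.1

Take $N_0$ large, as in Proposition 6.1. It does not depend on $N_1$.

In Case E, finitely many components $\alpha\subset\mathbb L\setminus\mathcal S$ of $\mathcal C$ meet $\Lambda_{N_0}$. By (G3), their matrices $\mathcal F_\alpha^{-1}$ are uniformly bounded outside a set of $w$ of relative measure $\varepsilon$. Remove this set, and then fix $N_1$ large. In Case O there are no such components. Finally take $\delta$ small, and remove the exceptional set of Proposition 6.1.

Let $w$ be a remaining point, and suppose its first inadmissible cube has generation $r$. Then $T=T(0,0)$ equals $F'(U_{r-1}(w))$. Put $s=s_{r-1}$. The estimates of sect. 6.2 give $\|V-f_\delta'(U_0)\|_s=o(\kappa)$.

We construct $H$ satisfying (6.2) at $w^*=w$, which is a contradiction. The norm is a weighted $\ell^1$ norm, so it suffices to treat each vector $\mathbf 1_x+\mathbf 1_{-x}$ with $x\in\mathbb L\cap\Lambda_{N_r}$. For $x\in\mathcal S$, this is Lemma 4.2(b). For the other $x$ it suffices to find $v$, supported in $\Lambda_{2N_r}$, with
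$$\|v\|_s\le A_re^{\phi_s(|x|)},\qquad\|Tv-\mathbf 1_x\|_s\le\tfrac12e^{\phi_s(|x|)}.\tag{6.4}$$
Indeed, $T$ commutes with reflection and with restriction to $\mathbb L$, so we can restrict $v$ and symmetrize it.

Let $|x|\le N_0$. If $x\notin\mathcal C$, take $v=g\mathbf 1_x/P(x)$. If $x\in\mathcal C$, use Lemma 4.2(a), noting that $T_\alpha=\mathcal F_\alpha+o(1)$.

Let $|x|>N_0$. Take $v$ from (5.4), with $R=\lceil\log^2|x|\rceil^{C_3}$. Then $\|v\|_s\le e^{4R}e^{\phi_s(|x|)}$, which gives the first bound in (6.4). For the second, put $L=|x|^{(1-\beta)/2}$ and split the sum over $y$.

If $|y-x|\le L$, then $\phi_s(|y|)\le\phi_s(|x|)+|y-x|+2/L$. By (5.4), these terms contribute at most $\frac13e^{\phi_s(|x|)}$.

If $|y-x|>L$, then $(Tv)(y)=\sum_zV(y-z)v(z)$, where $|z|$ and $|y-z|$ are at least $L/2$. We use the inequality
$$(\ell+\ell')^\beta\le\ell^\beta+\ell'^\beta-(1-\beta)\min(\ell,\ell')^\beta.$$
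It shows that these terms contribute at most
$$e^{-(1-\beta)(L/2)^\beta}\|V\|_s\|v\|_s\le\tfrac16e^{\phi_s(|x|)}.$$
This proves (6.4).

So all iterates are defined at $w$, and their limit solves (1.4). By Lemma 4.1 and (6.3), $\|U-U^{(0)}\|_1=O(\delta)$, and this improves to $O(g)$ for a pure power. The vector $\omega$ is Diophantine by (5.1), and $\omega-\lambda=O(g\kappa)$. We have removed a set of relative measure at most $3\varepsilon$. Returning to $a=2\delta w$ proves the proposition. $\square$

### 6.4 Conclusion

By Lemma 2.2, (N) implies goodness for even $p$. So Theorems 1 and 2 follow from Proposition 2.1 and the last estimates of sect. 6.3.

For Theorem 3 take $R_b=R(2,b)$. Condition (1.3) is (G1), Corollary 2.5 gives (G2), and Lemma 2.6 gives (G3). Hence (1.3) is sufficient.

Conversely, suppose that the sites persist and that $n\in\mathcal C$ has $|n|=3$. Since $\omega$ is nonresonant, the function $\mathcal U=\sum a_k\cos\varphi_k+\mathcal R$ satisfies the equation on all of $\mathbb T^b$. Its Fourier coefficient at $n$ gives
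$$(m-Q_\omega(n))\hat{\mathcal R}(n)+\widehat{f(\mathcal U)}(n)=0.$$
The first term is $O(\delta^4)$. The second is $c\prod_ka_k^{|n_k|}+O(\delta^4)$, with $c\ne0$. So $\prod_k|a_k/\delta|^{|n_k|}\le C\delta$ on $\mathcal G$. The relative measure of $\mathcal G$ then tends to zero with $\delta$, contradicting persistence. $\square$
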